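# Cutoff and a universal Gaussian profile for spin systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a uniform logarithmic Sobolev inequality forces cutoff, with a window of constant length, for every reversible spin system on a graph of slow volume growth. Neither monotonicity nor a small parameter is needed. From any initial configuration, after a short initial period, the total variation distance to equilibrium is asymptotically $\operatorname{erf}(\frac12\sqrt H)$, where $H$ is the relative entropy. On tori we determine the worst-case limit profile. This covers the planar Potts model at every temperature above the critical one, and the profile is new even for the Ising model. On arbitrary graphs of bounded degree, we prove that Dobrushin contraction gives a constant window from every initial state, without assuming reversibility.

## 1. Introduction

Barbour, Brightwell and Luczak [2] set out to explain the connection between contraction, concentration of measure and cutoff. They proposed a notion of cutoff in which the location may depend on the initial state but the window may not, and they verified it in two examples. We prove this form of cutoff for general spin systems.

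### 1.1 Setting

Let $G=(V,E)$ have $n$ vertices and maximum degree at most $\Delta\ge2$. Write $A^{+r}$ for the set of vertices within distance $r$ of $A$, and put $N[v]=v^{+1}$.

A *spin system* is the following Markov chain on $[q]^V$. Each vertex $v$ rings at rate one. Its spin is then replaced by a sample from a law $p_v(x,\cdot)$ that depends only on $x|_{N[v]}$. We write $x^{v,a}$ for $x$ with the spin at $v$ set to $a$.

Let $P_t$ be the semigroup, $\pi$ the stationary law and $\Omega$ its support. With $\|\cdot\|$ denoting total variation distance, put
$$\mathrm{tv}_x(t)=\|P_t(x,\cdot)-\pi\|,\qquad \mathrm{tv}(t)=\max_{x\in\Omega}\mathrm{tv}_x(t),\qquad H_x(t)=\mathrm{KL}(P_t(x,\cdot)\,\|\,\pi).$$
Constants depend only on $q$, $\Delta$ and the constants in the hypotheses.

Let $\pi^x_\Lambda$ be $\pi$ conditioned to agree with $x$ outside $\Lambda$. Put
$$\mathcal E^\nu_v(f,g)=\tfrac12\sum_{y,a}\nu(y)p_v(y,a)\,(f(y^{v,a})-f(y))(g(y^{v,a})-g(y)),\qquad \mathcal E_v=\mathcal E_v^\pi .$$

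**Condition (LS).** The chain is reversible, and there are constants $C_0\ge1$ and $\ell\ge0$ with the following property. For every $A\subset V$ there is a set $\Lambda$ with $A\subset\Lambda\subset A^{+\ell}$ such that
$$\operatorname{Ent}_{\pi^x_\Lambda}(f^2)\le C_0\sum_{v\in\Lambda}\mathcal E_v^{\pi^x_\Lambda}(f,f)\qquad\text{for all }x\in\Omega\text{ and all }f.$$

We call such a set $\Lambda$ *regular*. On lattices, uniform inequalities of this kind are the classical dynamical form of strong spatial mixing [17, 21].

### 1.2 Previous results

- **Monotone systems.** Lubetzky and Sly proved cutoff for the Ising model and related monotone systems under strong spatial mixing, with window $O(\log\log n)$ on tori [13]. They extended cutoff to graphs of slow growth [14]. For the Ising model on tori they obtained window $O(1)$ for all $\beta<\beta_c$ [15].
- **Non-monotone systems.** Cutoff was known at sufficiently high temperature [14]. In 2026, Sly and Yang [20] obtained window $O(1)$, and the location up to $O(1)$, for the Potts model on tori. They too require sufficiently high temperature.
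- **Arbitrary graphs.** Window $O(1)$ was known for the Ising model when $\beta\Delta$ is below a small constant [16]. Pedrotti and Salez [19] derive it from a local Poincaré inequality, and in particular from positive Bakry–Émery curvature. The curvature condition used for the Ising model in [18] amounts to roughly $\beta\Delta<0.28$ for large $\Delta$.
- **Profiles.** Limit profiles were known for independent spins [7], the Curie–Weiss model [12] and the Gaussian free field [10]. To my knowledge, none was known for an interacting finite-spin model on $\mathbb Z^d$ with $d\ge2$.

### 1.3 New results

Put
$$\Psi(u)=\operatorname{erf}(\tfrac12\sqrt u),\qquad \rho=\max\Big\{\log n,\ \max_v|v^{+\log^{10}n}|\Big\},\qquad t_0=C_0\log(8C_0\rho).$$
On graphs of polynomial growth, $t_0=O(\log\log n)$.

**Theorem 1 (universal profile).** *Consider a sequence of spin systems with $n\to\infty$ that satisfy (LS) and $\rho=n^{o(1)}$. Then*
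$$\sup_{x\in\Omega}\ \sup_{t\ge2t_0}\ \big|\mathrm{tv}_x(t)-\Psi(H_x(t))\big|\longrightarrow0. \tag{1}$$
*Let $t_x=\inf\{t:H_x(t)\le1\}$. For fixed $s\ge0$, uniformly over $x$ with $t_x\ge3t_0$,*
$$\mathrm{tv}_x(t_x+s)\le\Psi(e^{-4s/C_0})+o(1),\qquad \mathrm{tv}_x(t_x-s)\ge\Psi(e^{4s/C_0})-o(1). \tag{2}$$
*If no spin is constant on $\Omega$, then $t^*=\max_xt_x$ has order $\log n$, and the same bounds hold for $\mathrm{tv}(t^*\pm s)$. In particular there is cutoff with window $O(1)$.*

A *lattice model* is a family of spin systems on the tori $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, with $q\ge2$ and one translation-invariant update rule, reversible for
$$\pi(x)\propto\prod_v\zeta(x_v)\prod_{uv\in E}b(x_u,x_v).$$
Here $\zeta>0$, and $b\ge0$ is symmetric. We assume that for any spins $a_1,\dots,a_{2d}$, some spin $a$ has $b(a,a_i)>0$ for all $i$. Every partial configuration that violates no constraint then extends to an element of $\Omega$.

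**Theorem 2 (limit profile on tori).** *Suppose a lattice model satisfies (LS) uniformly for large $L$. Then its spectral gaps $\lambda_L$ converge to some $\lambda>0$. There are times*
$$t_L=\frac d{2\lambda}\log L+O(\log\log L)$$
*such that, for every $s\in\mathbb R$,*
$$\mathrm{tv}(t_L+s)\longrightarrow\operatorname{erf}\big(\tfrac12e^{-\lambda s}\big).$$

Section 5 checks (LS) for the heat-bath dynamics of the following models:

- the ferromagnetic $q$-state Potts model on $\mathbb Z^2$, for every $q$ and **every** $\beta<\beta_c(q)$;
- the ferromagnetic Ising model on $\mathbb Z^d$, for every $\beta<\beta_c(d)$;
- the hard-core model below the tree uniqueness threshold;
- proper colourings with $q\ge11\Delta/6$.

Our last theorem applies to expanders and to non-reversible systems. Define Dobrushin's matrix by
$$R_{uv}=\max\{\|p_v(x,\cdot)-p_v(y,\cdot)\|:\ x=y\text{ off }u\}.$$
Couple two copies of the chain by using the same clocks and, at each ring, a maximal coupling of the two update laws. We choose this coupling symmetrically, as a function of the two configurations on $N[v]$. Let $D_t$ be the set where the copies disagree. Consider two conditions, each with a constant $\kappa\in(0,1)$.

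**(D)** Every row sum and every column sum of $R$ is at most $1-\kappa$.

**(D′)** We have $|v^{+r}|\le e^{\psi(r)}$ for a fixed function $\psi(r)=o(r)$, and $\mathbb P(D_t\ne\emptyset)\le Ce^{-\kappa t}$ whenever $|D_0|=1$.

**Theorem 3 (contraction gives a constant window).** *Assume (D) or (D′), and let $t_{\rm mix}(x,\varepsilon)=\inf\{t:\mathrm{tv}_x(t)\le\varepsilon\}$. There is a constant $C$, independent of $n$, such that for all $x\in[q]^V$ and $\varepsilon\in(0,\frac12]$,*
$$t_{\rm mix}(x,\varepsilon)-t_{\rm mix}(x,1-\varepsilon)\le C\log(1/\varepsilon).$$

So there is cutoff from any initial states whose mixing times diverge. For Glauber dynamics on graphs of bounded degree, the worst-case mixing time is at least of order $\log n$ [11].

On every graph, (D) holds for colourings with $q>2\Delta$, since $R_{uv}\le1/(q-\Delta)$. It also holds for the Ising model with arbitrary fields when $\Delta\tanh|\beta|<1$, since $R_{uv}\le\tanh|\beta|$. For comparison, the tree uniqueness condition is $(\Delta-1)\tanh|\beta|<1$. We do not prove cutoff on expanders throughout the uniqueness regime, and Theorem 3 does not give a profile.

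### 1.4 Ideas

The reduction to a product chain, and the comparison with small tori, come from Lubetzky and Sly [13, 14]. Their reduction needs a rapidly coalescing grand coupling, hence monotonicity or very high temperature.

We replace that coupling by an entropy inequality. Cut the graph along thin random corridors. By (LS), the entropy that cannot be seen outside the corridors is a tiny fraction of the total entropy dissipation, so it disappears in time $o(1)$.

For Theorem 3 we verify, for all bounded functions at once, the gradient hypothesis behind the concentration inequality of [2]. This reduces to an estimate at a single time, which we prove by an integration by parts in the style of Bismut and Mecke.

## 2. Proof of Theorem 1

Throughout, $n$ is large, $x\in\Omega$ and $\mu_t=P_t(x,\cdot)$. All error terms are uniform in $x$. Put
$$t_1=20C_0\log n,\qquad w=\lceil\log^2n\rceil,\qquad \eta=\log^{-5}n.$$

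### 2.1 Preliminaries

We use the following facts from [8]. Suppose a finite reversible chain with stationary law $\nu$ satisfies $\operatorname{Ent}_\nu(f^2)\le C_0\mathcal E(f,f)$. Then its gap is at least $2/C_0$, and relative entropy decays at rate at least $4/C_0$. Its density $h_t$ from any initial state satisfies
$$\|h_t-1\|_2\le e^{1-2u/C_0}\quad\text{at}\quad t=u+\tfrac{C_0}4\log_+\log(1/\nu_{\min}),\quad u\ge0 .$$

Let $\Lambda$ be regular. Run the chain in $\Lambda$ with the other spins frozen at $x$. Applying (LS) to the indicator of one configuration shows that every atom of $\pi_\Lambda^x$ has mass at least $e^{-C_0|\Lambda|}$. By reversibility, $\|h_{2t}-1\|_\infty$ is at most the maximum of $\|h_t-1\|_2^2$ over initial states. Hence
$$\|h_t-1\|_\infty\le e^{-t/C_0}\qquad\text{for }t\ge C_0\log(8C_0|\Lambda|). \tag{3}$$
This applies in particular to $\Lambda=V$.

We also need finite speed of propagation. Consider the event that some self-avoiding path of $w$ vertices rings in order before time $t_1+1$. Its probability is at most
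$$n\,\Delta^w(t_1+1)^w/w!\le n^{-20}. \tag{4}$$
Disagreements spread only along paths that ring in order. So, outside this event, freezing any spins outside $B^{+w}$ does not change the evolution on $B$ up to time $t_1+1$. This holds for all sets $B$ at once.

Finally, let
$$J(\mu,\nu)=2\sum_y\big(\sqrt{\mu(y)}-\sqrt{\nu(y)}\big)^2 .$$
Taking marginals does not increase $J$. Changing both arguments by at most $\varepsilon$ in total variation changes $J$ by $O(\sqrt\varepsilon)$. If $\|d\mu/d\nu-1\|_\infty=o(1)$, Taylor expansion gives
$$J(\mu,\nu)=(1+o(1))\,\mathrm{KL}(\mu\|\nu)=(\tfrac12+o(1))\,\chi^2(\mu\|\nu). \tag{5}$$

### 2.2 Well-separated pieces

A *packing* $\mathcal B$ is a family of nonempty vertex sets at mutual distances greater than $5w$, each of diameter at most $\frac12\log^{10}n$ in $G$. Let $S$ denote its union.

For $B\in\mathcal B$, choose a regular set $\Lambda_B$ with $B^{+w}\subset\Lambda_B\subset B^{+2w}$. These sets are disjoint, pairwise non-adjacent and of size at most $\rho$. Start the chain at $x$ and freeze it outside $\Lambda_B$. Let $\nu^B_t$ be its marginal on $B$ at time $t$. Put
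$$\nu_t=\bigotimes_B\nu_t^B,\qquad \Phi_{\mathcal B}(t)=\tfrac12\sum_B\chi^2(\nu_t^B\,\|\,\nu_\infty^B).$$

**Lemma 4.** *Uniformly over packings and over $t\in[t_0,t_1+1]$:*

(a) $\sum_BJ(\mu_t|_B,\pi|_B)=(1+o(1))\Phi_{\mathcal B}(t)+o(1)$.

(b) $\|\mu_t|_S-\pi|_S\|=\Psi(\Phi_{\mathcal B}(t))+o(1)$.

(c) *For fixed $M$, if $\Phi_{\mathcal B}(t)\le M$ then* $\mathrm{KL}(\mu_t|_S\,\|\,\pi|_S)=\Phi_{\mathcal B}(t)+o(1)$.

*Proof.* The frozen chains are independent. By (4), and then by (3) at time $t_1$,
$$\|\mu_t|_S-\nu_t\|\le n^{-18},\qquad \|\pi|_S-\nu_\infty\|\le n^{-18}. \tag{6}$$
By (3), $d\nu^B_t/d\nu^B_\infty=1+u_B$ with $|u_B|\le1/\rho=o(1)$. Part (a) follows from (5) and (6).

For (b), pass to a subsequence along which $\Phi_{\mathcal B}(t)\to g\in[0,\infty]$. Suppose $g<\infty$. Under $\nu_\infty$, the sum $Z=\sum_B\log(1+u_B)$ has independent, uniformly small terms. Its mean tends to $-g$ and its variance to $2g$. By Lindeberg's theorem,
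$$\|\nu_t-\nu_\infty\|=\nu_\infty[(1-e^Z)_+]\longrightarrow\|\mathcal N(\sqrt{2g},1)-\mathcal N(0,1)\|=\Psi(g).$$
If $g=\infty$, the Hellinger affinity $\prod_B(1-\frac14J(\nu_t^B,\nu_\infty^B))$ tends to zero, so the distance tends to one. Now use (6).

For (c), equation (5) gives $\mathrm{KL}(\nu_t\|\nu_\infty)=\Phi_{\mathcal B}(t)+o(1)$. We must replace both measures.

The chain that updates only $\bigcup_B\Lambda_B$ stays in $\Omega$. So $\nu_t$ and $\nu_\infty$ are supported within the support of $\pi|_S$. All atoms of $\pi|_S$ and of $\nu_\infty$ have mass at least $e^{-C_0n}$. Moving a law on $[q]^S$ by $\varepsilon$ in total variation changes its Shannon entropy by $O(\varepsilon n+\varepsilon\log(1/\varepsilon))$. Hence (6) gives
$$\mathrm{KL}(\mu_t|_S\,\|\,\pi|_S)=\mathrm{KL}(\nu_t\|\nu_\infty)+\nu_t\Big[\log\frac{\nu_\infty}{\pi|_S}\Big]+o(1).$$
The logarithm is at most $C_0n$ in absolute value. By (6) and Markov's inequality, it is $O(n^{-9})$ outside a set of $\nu_\infty$-measure at most $2n^{-9}$. Since $1+\chi^2(\nu_t\|\nu_\infty)\le e^{2M}$, Cauchy–Schwarz shows that this set has $\nu_t$-measure $O(n^{-4})$. So the expectation of the logarithm is $o(1)$. ∎

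Call a random packing *thin* if $\mathbf P\big(v\in(V\setminus S)^{+\ell}\big)\le\eta$ for every vertex $v$.

**Lemma 5.** *A thin random packing exists.*

*Proof.* We use the random partition of Calinescu, Karloff and Rabani [5]. Let $r_0=\lceil\log^9n\rceil$. Choose a uniform ordering of $V$ and an independent uniform integer $r\in(r_0,2r_0]$. Assign each vertex to the first vertex within distance $r$ of it. In each resulting class, keep the vertices $v$ for which $v^{+5w}$ lies in the class. The nonempty sets obtained form a packing.

If $v\in(V\setminus S)^{+\ell}$, the partition splits the ball $Q=v^{+6w}$. Then the first vertex $z$ within distance $r$ of $Q$ satisfies
$$\operatorname{dist}(z,Q)\le r<\operatorname{dist}(z,Q)+12w.$$
List the vertices by increasing distance from $Q$. The $j$-th can play the role of $z$ only if $r$ lies in the displayed range and it precedes the previous $j-1$ vertices in the random ordering. This has probability at most $12w/(r_0j)$. The sum over $j$ is $O(\log^{-6}n)$. ∎

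### 2.3 The corridors carry no information

**Proposition 6.** *Fix $M$. Take a thin random packing and a time $t\in[2t_0,t_1]$. Suppose that $\Phi_{\mathcal B}\le M$ on $[t,t+1]$ for every possible value $\mathcal B$ of the packing. Let $\Phi^*$ be the maximum of $\Phi_{\mathcal B}(t)$ over these values. Then*
$$H_x(t)=\Phi^*+o(1),\qquad \mathrm{tv}_x(t)=\Psi(\Phi^*)+o(1).$$

*Proof.* **Step 1: a differential inequality.** Write $H=H_x$ and $h_u=d\mu_u/d\pi$. For each value of the packing, choose a regular set $U$ with $V\setminus S\subset U\subset(V\setminus S)^{+\ell}$. Use the chain rule, the inclusion $U^c\subset S$, condition (LS) and the inequality $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$. They give
$$
\begin{aligned}
H(u)&=\mathrm{KL}(\mu_u|_{U^c}\|\pi|_{U^c})+\sum_y\pi(y)\operatorname{Ent}_{\pi^y_U}(h_u)\\
&\le \mathrm{KL}(\mu_u|_S\|\pi|_S)+\frac{C_0}4\sum_{v\in U}\mathcal E_v(h_u,\log h_u).
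\end{aligned}
$$
The terms $\mathcal E_v(h_u,\log h_u)$ are nonnegative, and their sum over all $v\in V$ is $-H'(u)$. Averaging over the packing gives
$$H(u)\le\mathbf E\,\mathrm{KL}(\mu_u|_S\|\pi|_S)-\frac{C_0\eta}4H'(u). \tag{7}$$

**Step 2: regularity in time.** Put $\delta=\log^{-3}n$. We claim that, uniformly in $\mathcal B$,
$$\Phi_{\mathcal B}(u)=\Phi_{\mathcal B}(t)+o(1)\qquad\text{for }u\in[t-\delta,t]. \tag{8}$$

Let $\mathcal L_B$ be the generator of the frozen chain in $\Lambda_B$, and let $h^B_u$ be its density. For $z\in\mathbb C$, let $u_{B,z}$ be the conditional expectation under $\pi^x_{\Lambda_B}$, given the spins in $B$, of
$$e^{(z-t_0)\mathcal L_B}(h^B_{t_0}-1).$$
Then $\Phi_{\mathcal B}(z)=\frac12\sum_B\nu^B_\infty[u_{B,z}^2]$ extends $\Phi_{\mathcal B}$ to an entire function. Since $\mathcal L_B$ is self-adjoint and nonpositive, $\|u_{B,z}\|_2\le1$ for $\operatorname{Re}z\ge t_0$. In particular $|\Phi_{\mathcal B}(z)|\le n$ for $|z-t|\le4$.

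Let $p$ be the Taylor polynomial of $\Phi_{\mathcal B}$ at $t$, of degree $k=\lceil2\log n\rceil$. By Cauchy's estimates, $|\Phi_{\mathcal B}-p|\le n4^{-k}\le1/n$ on $[t-1,t+1]$.

Let $M'$ be the maximum of $|p|$ on $[t-\delta,t+1]$. Markov's inequality for polynomials gives $|p'|\le2k^2M'$ on that interval. Hence
$$M'\le M+1+2k^2\delta M'.$$
Since $k^2\delta\to0$, we get $M'=O(1)$. So $p$ varies by $o(1)$ on $[t-\delta,t]$, which proves (8).

**Step 3: conclusion.** By (8) and Lemma 4(c), the first term on the right of (7) is at most $\Phi^*+o(1)$ on $[t-\delta,t]$. Also $H\le C_0n$. Integrating (7) over this interval gives
$$H(t)\le\Phi^*+o(1)+C_0n\,e^{-4\delta/(C_0\eta)}=\Phi^*+o(1),$$
because $\delta/\eta=\log^2n$.

Now take a packing that attains $\Phi^*$. Lemma 4(c) gives
$$H(t)\ge \mathrm{KL}(\mu_t|_S\|\pi|_S)=\Phi^*+o(1),$$
which proves the first claim.

Let $\tilde\mu$ have marginal $\mu_t|_S$ on $S$, and the same conditional law as $\pi$ given the spins in $S$. By the chain rule,
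$$\mathrm{KL}(\mu_t\|\tilde\mu)=H(t)-\mathrm{KL}(\mu_t|_S\|\pi|_S)=o(1).$$
Pinsker's inequality gives $\|\mu_t-\tilde\mu\|=o(1)$. Since $\|\tilde\mu-\pi\|=\|\mu_t|_S-\pi|_S\|$, Lemma 4(b) proves the second claim. ∎

### 2.4 Completion of the proof

For $t\ge t_1$, both terms in (1) are $o(1)$ by (3). Take any sequences $x$ and $t\in[2t_0,t_1]$, and pass to a subsequence along which $\mathrm{tv}_x(t)$ converges.

If the limit is one, then $H_x(t)\to\infty$, so the difference in (1) tends to zero. Otherwise $\mathrm{tv}_x$, being non-increasing, stays bounded away from one on $[t,t+1]$. By Lemma 4(b), all the functions $\Phi_{\mathcal B}$ are uniformly bounded there. Lemma 5 and Proposition 6 then give (1).

The bounds (2) follow from (1) and $H_x(t+s)\le e^{-4s/C_0}H_x(t)$.

It remains to show that $t^*$ has order $\log n$. Equation (3) gives $t^*\le t_1$. For the lower bound, choose for each $v$ a spin $a$ such that $g_v(y)=\mathbf 1\{y_v=a\}$ is not constant on $\Omega$. We have $\mathcal E_v(g_v,g_v)\le\min\{\pi[g_v],1-\pi[g_v]\}$. Applying (LS) to $g_v$ and $1-g_v$ shows that both have mean at least $e^{-C_0}$. Hence
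$$\operatorname{Var}_\pi g_v\ge\tfrac12e^{-C_0},\qquad \mathcal E_v(g_v,g_v)\le2\operatorname{Var}_\pi g_v. \tag{9}$$
The spectral theorem and Jensen's inequality give $\operatorname{Var}_\pi(P_tg_v)\ge ce^{-4t}$.

Choose greedily a packing of at least $n/\rho$ singletons. Recall that $J(\mu,\nu)\ge\|\mu-\nu\|^2$. Averaging over $x\sim\pi$ shows that, for some $x$, the sum in Lemma 4(a) is at least $cne^{-4t}/\rho$. This diverges at $t=\frac15\log n$, which exceeds $t_0$. By Lemma 4(a,b), $\mathrm{tv}(\frac15\log n)\to1$. So $t^*\ge\frac15\log n$, and the bounds for $\mathrm{tv}(t^*\pm s)$ follow from (1) as before. ∎

## 3. Proof of Theorem 2

Here $n=L^d$ and $t_0=O(\log\log L)$. Let $r$ be any integer in
$$I_L=[\log^8n,\ \log^9n].$$
All estimates below are uniform in $r$. Since $r^d\le\rho$, the bound (3) applies on $\mathbb T_r$ from time $t_0$ onwards. By (LS) and (9), $2/C_0\le\lambda_r\le2$.

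Let $h^y_t$ be the density at time $t$ of the chain on $\mathbb T_r$ started at $y$. Put
$$\phi(t)=\tfrac12\max_y\|h^y_t-1\|_2^2,\qquad \mathcal A(t)=(L/r)^d\phi(t).$$

**Step 1: the shape of $\mathcal A$.** In an orthonormal eigenbasis, $\|h^y_t-1\|_2^2=\sum_{j\ge1}e^{-2\gamma_jt}f_j(y)^2$, where $\gamma_j\ge\gamma_1=\lambda_r$. So
$$g(t)=\log\phi(t)+2\lambda_rt$$
is convex and non-increasing. It is at least $-\log2$, since $\max f_1^2\ge1$. Also $g(t_0)\le2\lambda_rt_0$ by (3).

Thus $g=O(\log\log L)$ on $[t_0,\infty)$. By convexity, its slope at $u>t_0$ is $O(t_0/(u-t_0))$. Let $t_{L,r}$ solve $\mathcal A(t)=1$. It follows that, for fixed $s$,
$$t_{L,r}=\frac{d\log L}{2\lambda_r}+O(\log\log L),\qquad \mathcal A(t_{L,r}+s)=e^{-2\lambda_rs}+o(1). \tag{10}$$
Fix $s$ and put $t=t_{L,r}+s$. This time lies in $[2t_0,t_1]$.

**Step 2: comparing the tori.** Let $B$ be a box with sides at most $r-6w$. Let $\hat B$ be $B$ enlarged by $2w$ in each direction, so that $\hat B$ embeds in both tori. Start the two chains from configurations that agree on $\hat B$.

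By (4), their marginals on $B$ differ by $O(n^{-20})$ up to time $t_1+1$. By (3) at time $t_1$, so do their stationary marginals. Hence, up to time $t_1+1$, the $J$-distances to equilibrium on $B$ differ by $O(n^{-10})$ between the two tori.

**Step 3: upper bound.** Cut each coordinate cycle of $\mathbb T_L$ into $\lceil L/r\rceil$ arcs with lengths in $[r/2,r]$. Remove $3w$ sites from each end of every arc. Form the product boxes, and translate the whole family uniformly at random. This is a thin random packing with $(1+o(1))(L/r)^d$ boxes.

For any $x\in\Omega$, each restriction $x|_{\hat B}$ extends to an admissible configuration on $\mathbb T_r$. Step 2, (5) and Lemma 4(a) therefore give
$$\Phi_{\mathcal B}(u)\le(1+o(1))\mathcal A(u)+o(1)\qquad\text{for }u\in[t,t+1].$$
Since $\mathcal A$ decreases, Proposition 6 applies. It gives $\mathrm{tv}(t)\le\Psi(\mathcal A(t))+o(1)$.

**Step 4: lower bound.** Work first on $\mathbb T_r$. Let $y$ attain $\phi(t)$, and put $h=h_t^y$ and $\chi(u)=\|h^y_u-1\|_2^2$. The function $\chi$ is log-convex, with $\chi(t_0)\le1$ and $\chi(t)\ge e^{-2\lambda_rt}$. Hence
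$$\frac{2\sum_v\mathcal E_v(h,h)}{\chi(t)}=-(\log\chi)'(t)\le\frac{2\lambda_rt}{t-t_0}\le8 .$$

Let $B$ be a uniformly placed cube of side $r-6w$. Choose a regular set $U$ with $B^c\subset U\subset(B^c)^{+\ell}$. The Poincaré inequality in $U$ gives
$$\big\|h-\pi[h\mid\text{spins in }B]\big\|_2^2\le\sum_z\pi(z)\operatorname{Var}_{\pi^z_U}h\le\frac{C_0}2\sum_{v\in U}\mathcal E_v(h,h).$$
The right side has average $O(w/r)\chi(t)$. So for some $B$, the marginal on $B$ has $\chi^2$-distance $(1-o(1))\chi(t)$ from equilibrium. By (5), its $J$-distance is $(1+o(1))\phi(t)$.

Place $\lfloor L/r\rfloor^d$ copies of $y|_{\hat B}$ along a grid of spacing $r$ in $\mathbb T_L$, and extend them to some $x\in\Omega$. The copies of $B$ form a packing. Step 2 and Lemma 4(a,b) give $\mathrm{tv}_x(t)\ge\Psi(\mathcal A(t))-o(1)$. We have now proved that
$$\mathrm{tv}(t_{L,r}+s)=\Psi(e^{-2\lambda_rs})+o(1). \tag{11}$$

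**Step 5: convergence of the gaps.** The function $\mathrm{tv}$ is monotone and does not depend on $r$. So (11) gives $|t_{L,r}-t_{L,r'}|\le1$ for all $r,r'\in I_L$ when $L$ is large. By (10),
$$|\lambda_r-\lambda_{r'}|=O(\log\log L/\log L).$$
Apply this with $L,L^2,L^4,\dots$ in place of $L$. Consecutive intervals share an integer, and the errors are summable. Hence $\lambda_r$ converges to some $\lambda\ge2/C_0$, and $|\lambda_r-\lambda|=O(\log\log L/\log L)$ for $r\in I_L$. Taking $t_L=t_{L,r}$ in (10) and (11) proves the theorem. ∎

## 4. Proof of Theorem 3

Under either hypothesis the coupled copies coalesce. So $\pi$ is unique and $P_t(x,\cdot)\to\pi$ for every $x$. Put
$$\Gamma g(x)=\sum_{v,a}p_v(x,a)\,(g(x^{v,a})-g(x))^2.$$
The martingale $P_{t-u}g(X_u)$, used in [2], gives
$$\operatorname{Var}_xg(X_t)=\int_0^tP_{t-u}\Gamma(P_ug)(x)\,du. \tag{12}$$

### 4.1 A criterion at a single time

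**Lemma 7.** *Suppose that for some $T>0$,*
$$\Gamma(P_Tg)(x)\le\frac1{2T}\operatorname{Var}_xg(X_T)\qquad\text{for all }x\text{ and }g. \tag{13}$$
*If $\mathrm{tv}_x(t)\le1-\varepsilon$, then $\mathrm{tv}_x(t+kT)\le(2^{1-k}/\varepsilon)^{1/2}$ for every integer $k\ge1$.*

*Proof.* Let $0\le f\le1$ and $\alpha(u)=\|\Gamma(P_uf)\|_\infty$. For $u\ge T$, apply (13) and (12) to $g=P_{u-T}f$. This gives
$$\alpha(u)\le\min\Big\{\frac1{8T},\ \frac1{2T}\int_{u-T}^u\alpha\Big\}.$$
By induction, $\alpha\le2^{-k-2}/T$ on $[kT,\infty)$. Hence $\int_{kT}^\infty\alpha\le2^{-k-1}$. By (12), the function $g=P_{kT}f$ has variance at most $2^{-k-1}$ under every $\mu_t=P_t(x,\cdot)$, and so also under $\pi$.

As in [19], let $\nu$ be the normalization of $\mu_t\wedge\pi$. Then $\nu\le\mu_t/\varepsilon$ and $\nu\le\pi/\varepsilon$. By Cauchy–Schwarz, both $\mu_t[g]$ and $\pi[g]$ lie within $(2^{-k-1}/\varepsilon)^{1/2}$ of $\nu[g]$. Take the supremum over $f$. ∎

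It therefore suffices to prove the following bound for $T\ge1$, with constants independent of $n$:
$$\Gamma(P_Tg)(x)\le Ce^{-cT}\operatorname{Var}_xg(X_T). \tag{14}$$

### 4.2 Integration by parts

Fix $x$ and $T$. Let $\omega$ be the rings in $V\times[0,T]$, each carrying an independent uniform mark $U\in[0,1)$. A ring at $v$ with local configuration $z$ produces the spin $\varphi_v(z,U)$, where $\varphi_v(z,\cdot)$ is a step function with law $p_v(z,\cdot)$.

Choose interval exchanges $\theta_{v,z,z'}$ of $[0,1)$ such that the pair $(\varphi_v(z,U),\varphi_v(z',\theta_{v,z,z'}U))$ has our maximal coupling. We may require $\theta_{v,z,z}=\mathrm{id}$ and $\theta_{v,z',z}=\theta_{v,z,z'}^{-1}$.

Run one copy from $y$ using $\omega$. Run its *partner* from $y'$, transforming each mark by the appropriate $\theta$. The partner's noise is $\Theta_{y,y'}\omega$, where $\Theta_{y,y'}$ is a measure-preserving bijection with inverse $\Theta_{y',y}$. Let $E_{y,y'}$ be the set of $\omega$ for which the copies differ at time $T$. Then $\Theta_{y,y'}$ maps $E_{y,y'}$ onto $E_{y',y}$.

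Fix $\tau\in(0,1)$ with $e\Delta(\Delta\tau)^{1/3}\le\frac12$. Consider the subgraph induced by $v$ and the vertices that ring during $[0,\tau]$, and let $\mathcal C_v$ be the component of $v$ in it. Let $k_v$ be the number of rings in $\mathcal C_v\times[0,\tau]$. The cluster is dominated by a subcritical branching process, so each moment of $k_v$ is bounded by a constant. Counting paths gives
$$\mathbb P(u\in\mathcal C_v)\le(\Delta\tau)^{\operatorname{dist}(u,v)}. \tag{15}$$

A *move* is a pair $m=(v,a)$ with $a\ne x_v$ and $p_m:=p_v(x,a)>0$. Write $x^m=x^{v,a}$. Let $F_m$ be the event that the first ring in $\mathcal C_v\times[0,\tau]$ is at $v$ and has $\varphi_v(x,U)=a$. On $F_m$, let $\omega^-$ be $\omega$ with that ring deleted.

Define a random operation $I_m$ as follows.

1. List the $k_v$ marked rings of $\mathcal C_v\times[0,\tau]$ in time order.
2. Put a new ring at $v$ at the front of the list, with mark uniform on $\{U:\varphi_v(x,U)=a\}$.
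3. Give the list new times, namely the order statistics of $k_v+1$ independent uniform points of $[0,\tau]$.

For a given cluster $\mathcal C$, a list of $k$ marked rings has Poisson weight $e^{-\tau|\mathcal C|}\tau^k/k!$, and its times are uniform order statistics. Adding a ring at $v$ does not change $\mathcal C_v$. So the law of $I_m\omega$ has density $k_v\mathbf 1_{F_m}/(\tau p_m)$ with respect to the law of $\omega$.

No vertex on the outer boundary of $\mathcal C_v$ rings during $[0,\tau]$. Retiming the list therefore affects neither a chain nor its partner from time $\tau$ onwards. In particular, from time $\tau$ onwards, the chain from $x$ driven by $I_m\omega$ equals the chain from $x^m$ driven by $\omega$.

Now put $E_m=E_{x,x^m}$ and $\hat\omega=I_m\Theta_{x,x^m}\omega$. Define
$$W_m=\frac{k_v}{\tau}\,\mathbf 1_{F_m}\mathbf 1\{\omega^-\in E_{x^m,x}\}-p_m\mathbf 1_{E_m}.$$
The density of $I_m\omega$ and the properties of $\Theta$ give, for every square-integrable $\Xi$,
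$$\mathbb E[W_m\Xi]=p_m\,\mathbb E\big[\mathbf 1_{E_m}(\omega)\,(\Xi(\hat\omega)-\Xi(\omega))\big]. \tag{16}$$

Taking $\Xi=1$ shows that $\mathbb EW_m=0$. Next take $\Xi=g(X_T)$, where $X$ starts at $x$. Then $\Xi(\hat\omega)$ is $g$ evaluated at the partner started from $x^m$, and it equals $\Xi(\omega)$ off $E_m$. Hence
$$\mathbb E[W_mg(X_T)]=p_m\big(P_Tg(x^m)-P_Tg(x)\big).$$
Put $\xi_m=W_m/\sqrt{p_m}$. The operator norm of a symmetric matrix is at most its largest absolute row sum, so
$$\Gamma(P_Tg)(x)=\sum_m\operatorname{Cov}(g(X_T),\xi_m)^2\le\Big(\max_m\sum_{m'}|\mathbb E\xi_m\xi_{m'}|\Big)\operatorname{Var}_xg(X_T). \tag{17}$$

### 4.3 Correlations require a collision

Fix moves $m=(v,a)$ and $m'=(v',a')$. We apply (16) with $\Xi=W_{m'}$. The cluster of $v'$ in $\hat\omega$ lies in $\mathcal C_v\cup\mathcal C_{v'}$. Hence
$$|W_{m'}(\hat\omega)-W_{m'}(\omega)|\le Z:=C(1+k_v+k_{v'}).$$

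Let $Y^1$ and $Y^2$ be the partners of $X$ started from $x^m$ and $x^{m'}$. On $F_{m'}$, consider the chain from $x^{m'}$ driven by $\omega^-$, where the deleted ring is the first one of $\mathcal C_{v'}$. It equals $X$ from time $\tau$ onwards. Let $Y^3$ be its partner started from $x$. Off $F_{m'}$, put $Y^3=X$.

For $t\ge\tau$, let $D^j_t$ be the set where $Y^j_t$ and $X_t$ differ. Then $D_\tau^1\subset\mathcal C_v$ and $D^2_\tau,D^3_\tau\subset\mathcal C_{v'}$. The variable $W_{m'}$ is determined by $k_{v'}$, $\mathbf 1_{F_{m'}}$, $D^2_T$ and $D^3_T$.

Let $\mathcal K$ be the event that $\operatorname{dist}(\mathcal C_v,\mathcal C_{v'})\le2$, or that $\operatorname{dist}(D^1_t,D^j_t)\le2$ for some $t\in[\tau,T]$ and some $j\in\{2,3\}$.

**Claim.** *Off $\mathcal K$ we have $W_{m'}(\hat\omega)=W_{m'}(\omega)$.*

*Proof.* Up to time $\tau$, the two noises differ only in $\mathcal C_v$. So $\mathcal C_{v'}$, its rings and all evolutions inside it are unchanged.

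After time $\tau$, the chain from $x$ driven by $\hat\omega$ is $Y^1$. We show by induction over the rings that, for $j=2,3$, its $j$-th partner equals $Y^j$ on $D^j$ and $Y^1$ elsewhere. A ring at $u$ with $N[u]\cap D^j=\emptyset$ creates no disagreement under either noise. If $N[u]$ meets $D^j$, it does not meet $D^1$. Then the mark and both local configurations are the same under the two noises.

So the disagreement sets $D^2$ and $D^3$ are the same under $\omega$ and $\hat\omega$. ∎

We now bound the probability of $\mathcal K$. Put $K_s=e^{s(R-I)}$. After a ring at $z$, two coupled copies with disagreement set $D$ disagree at $z$ with probability at most $\sum_{u\in D}R_{uz}$. So the row vector $\mathbf 1_D$ has drift at most $\mathbf 1_D(R-I)$. Under (D) this gives $\mathbb P(E_m)\le e^{-\kappa T}$. Under either hypothesis, Cauchy–Schwarz then gives
$$\mathbb E[Z\mathbf 1_{E_m}]\le Ce^{-\kappa T/2}. \tag{18}$$

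Fix $j\in\{2,3\}$, and let $\sigma$ be the first time $t\ge\tau$ with $\operatorname{dist}(D^1_t,D^j_t)\le2$. Let $\mathcal F_\tau$ be generated by the noise up to time $\tau$. Put
$$f_t(z,z')=\mathbb P(z\in D^1_t,\ z'\in D^j_t,\ \sigma>t\mid\mathcal F_\tau).$$
Before $\sigma$, no ring can change both sets. Therefore $\dot f\le(R-I)^{\top}f+f(R-I)$ entrywise. Since $R\ge0$, this integrates to
$$f_t(z,z')\le(\mathbf 1_{\mathcal C_v}K_{t-\tau})(z)\,(\mathbf 1_{\mathcal C_{v'}}K_{t-\tau})(z').$$

After time $\tau$, the time $\sigma$ can occur only at a ring adjacent to $z$ or $z'$, for some $z\in D^1$ and $z'\in D^j$ at distance $3$. Each such pair contributes rate at most $2\Delta$. Define the symmetric matrices
$$\mathsf N(u,u')=\mathbf 1\{\operatorname{dist}(u,u')\le3\},\qquad \mathsf M(u,u')=(\Delta\tau)^{\operatorname{dist}(u,u')/3},$$
$$\mathsf Q=\mathsf N+4\Delta\int_0^TK_s\mathsf NK_s^\top ds.$$
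Summing over $j$ gives
$$\mathbb P(\mathcal K\mid\mathcal F_\tau)\le\sum_{u\in\mathcal C_v,\ u'\in\mathcal C_{v'}}\mathsf Q(u,u').$$
The variable $Z$ is $\mathcal F_\tau$-measurable. Hölder's inequality with three exponents equal to $3$, together with (15), gives
$$\mathbb E[Z\mathbf 1_{\mathcal K}]\le C(\mathsf{MQM})(v,v'). \tag{19}$$

Combine (16), the claim, (18) and (19). The roles of $m$ and $m'$ can be exchanged, and $\min(p_m,p_{m'})\le\sqrt{p_mp_{m'}}$. Hence
$$|\mathbb E\xi_m\xi_{m'}|\le C\min\big\{e^{-\kappa T/2},\ (\mathsf{MQM})(v,v')\big\}. \tag{20}$$

### 4.4 Summation

For $0<\gamma\le1$, the norm
$$\|A\|_{(\gamma)}=\max_u\sum_{u'}e^{\gamma\operatorname{dist}(u,u')}|A(u,u')|$$
is submultiplicative. Our choice of $\tau$ gives $\|\mathsf M\|_{(\gamma)}\le2$. Use the first bound in (20) when $\operatorname{dist}(v,v')\le r$, and the second otherwise. For every $r>0$,
$$\sum_{m'}|\mathbb E\xi_m\xi_{m'}|\le C|v^{+r}|\,e^{-\kappa T/2}+Ce^{-\gamma r}\|\mathsf Q\|_{(\gamma)}. \tag{21}$$

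Under (D), choose $\gamma$ with $e^\gamma(1-\kappa)\le1-\kappa/2$. The matrix $R$ vanishes beyond distance one, so both $K_s$ and $K_s^\top$ have norm at most $e^{-\kappa s/2}$. Thus $\|\mathsf Q\|_{(\gamma)}\le C$. Take $r=\kappa T/(4\log\Delta)$, so that $|v^{+r}|\le2e^{\kappa T/4}$.

Under (D′), take $\gamma=1$. The entries of $R$ are at most one, so $\|\mathsf Q\|_{(1)}\le Ce^{C'T}$. Take $r=(C'+1)T$, so that $|v^{+r}|\le e^{o(T)}$.

In both cases (21) is at most $Ce^{-cT}$. With (17), this proves (14). So (13) holds for a large constant $T$, and Lemma 7 proves Theorem 3. ∎

## 5. Verifying (LS)

We use the following theorem of Chen, Liu and Vigoda [6], in the form given in [4]. Consider a Gibbs measure with pair interactions on a graph of bounded degree. Suppose that, under every feasible pinning of a set of spins:

- the configuration space is connected by single-site changes;
- the positive one-site marginals are at least $b_0>0$;
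- the largest eigenvalue of the influence matrix is at most $\eta_0$ (*spectral independence*).

Then
$$\operatorname{Ent}_\pi f\le C(\Delta,b_0,\eta_0)\sum_v\pi[\operatorname{Ent}_vf],$$
where $\operatorname{Ent}_v$ is the entropy conditional on all spins except the one at $v$.

The hypotheses are preserved by pinning. For heat-bath rates, $\pi[\operatorname{Ent}_vf^2]\le C(b_0)\mathcal E_v(f,f)$. So (LS) holds with $\ell=0$.

The hypotheses hold for the hard-core model below the tree uniqueness threshold [6] and for colourings with $q\ge11\Delta/6$ [4]. On graphs of polynomial growth, strong spatial mixing makes the influences summable, and so implies spectral independence. The ferromagnetic Ising model on $\mathbb Z^d$ has strong spatial mixing for all $\beta<\beta_c$ [9].

**The planar Potts model.** Correlations decay exponentially for every $\beta<\beta_c(q)$ [3]. Alexander [1] proved that this implies strong mixing, uniformly over finite simply connected sets and boundary conditions. That is, changing one boundary spin has an exponentially small effect on the joint law of distant spins.

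Fix a large $k$. Cut the torus along a product grid into cells with sides in $[k,2k]$. Let $\Lambda$ be a union of cells and $Q$ a $k\times k$ square. The components of $Q\cap\Lambda$ are rectangles or L-shapes. So changing one boundary spin moves the Gibbs measure on $Q\cap\Lambda$ by $O(\log^2k)$ in the Wasserstein distance for the Hamming metric.

Each site lies in $k^2$ squares and is adjacent to $4k$ others. For large $k$, the heat-bath dynamics with blocks $Q\cap\Lambda$ therefore contracts by path coupling, uniformly in $\Lambda$ and the boundary condition. Changing one boundary cell affects $O(1)$ blocks, so it moves $\pi_\Lambda^x$ by $O(1)$ in Wasserstein distance.

Now regard each cell as a single spin. The last bound controls the absolute row sums of the influence matrix, so the cell system is spectrally independent. The theorem above factorizes entropy over cells. Each cell has bounded size and positive rates, so it satisfies a logarithmic Sobolev inequality with a bounded constant. Hence every union of cells is regular, and (LS) holds with $\ell=4k$.

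## References

1. K. S. Alexander, Mixing properties and exponential decay for lattice systems in finite volumes, *Ann. Probab.* 32 (2004).
2. A. D. Barbour, G. Brightwell, M. Luczak, Long-term concentration of measure and cut-off, arXiv (2019); *Stochastic Process. Appl.* 152 (2022).
3. V. Beffara, H. Duminil-Copin, The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$, *Probab. Theory Related Fields* 153 (2012).
4. A. Blanca, P. Caputo, Z. Chen, D. Parisi, D. Štefankovič, E. Vigoda, On mixing of Markov chains: coupling, spectral independence, and entropy factorization, *Electron. J. Probab.* 27 (2022).
5. G. Calinescu, H. Karloff, Y. Rabani, Approximation algorithms for the 0-extension problem, *SIAM J. Comput.* 34 (2005).
6. Z. Chen, K. Liu, E. Vigoda, Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion, *STOC* (2021).
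7. P. Diaconis, R. Graham, J. Morrison, Asymptotic analysis of a random walk on a hypercube with many dimensions, *Random Structures Algorithms* 1 (1990).
8. P. Diaconis, L. Saloff-Coste, Logarithmic Sobolev inequalities for finite Markov chains, *Ann. Appl. Probab.* 6 (1996).
9. J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, *Probab. Theory Related Fields* 186 (2023).
10. S. Ganguly, R. Gheissari, Cutoff for the Glauber dynamics of the lattice free field, arXiv:2108.07791.
11. T. Hayes, A. Sinclair, A general lower bound for mixing of single-site dynamics on graphs, *Ann. Appl. Probab.* 17 (2007).
12. L. Karageorgiou, K.-I. Prodromidis, Limit profile for the high-temperature Curie–Weiss model, arXiv:2510.18793.
13. E. Lubetzky, A. Sly, Cutoff for the Ising model on the lattice, *Invent. Math.* 191 (2013).
14. E. Lubetzky, A. Sly, Cutoff for general spin systems with arbitrary boundary conditions, *Comm. Pure Appl. Math.* 67 (2014).
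15. E. Lubetzky, A. Sly, Information percolation and cutoff for the stochastic Ising model, *J. Amer. Math. Soc.* 29 (2016).
16. E. Lubetzky, A. Sly, Universality of cutoff for the Ising model, *Ann. Probab.* 45 (2017).
17. F. Martinelli, E. Olivieri, Approach to equilibrium of Glauber dynamics in the one phase region II, *Comm. Math. Phys.* 161 (1994).
18. F. Pedrotti, J. Salez, A new cutoff criterion for non-negatively curved chains, arXiv:2501.13079.
19. F. Pedrotti, J. Salez, The local product condition implies cutoff, arXiv:2607.05345.
20. A. Sly, S. Yang, Information percolation and cutoff for Potts Glauber dynamics, arXiv:2608.26259.
21. D. Stroock, B. Zegarliński, The logarithmic Sobolev inequality for discrete spin systems on a lattice, *Comm. Math. Phys.* 149 (1992).
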